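# Łojasiewicz Exponents and the Topology of Quasi–Homogeneous Singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Łojasiewicz exponent is not a topological invariant of isolated quasi–homogeneous hypersurface singularities. A single topological type can contain quasi–homogeneous germs with arbitrarily many different exponents, and the ratio of two of these can be arbitrarily large. The germs come from multiplicative relations among weights, which we produce in closed form, and from a stabilization theorem for Seifert forms. As a second application, we give a counterexample to Arnold's corank problem in every dimension $n\ge 10^4$. It can be checked by hand.

## Introduction

This article is concerned with the Łojasiewicz exponent $\mathcal L(f)$ of an isolated singularity $f:(\mathbf C^n,0)\to(\mathbf C,0)$. This is the infimum of the numbers $\theta$ for which an inequality $|\nabla f(z)|\ge c|z|^\theta$ with $c>0$ holds near the origin. It determines which jet of $f$ fixes the topological type. Conversely, for plane curves the topological type determines $\mathcal L(f)$. The question whether this persists in more variables goes back to Teissier [Te].

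The best studied case is that of quasi–homogeneous germs. For $n=3$ the answer was shown to be positive in [KOP], by combining a formula for $\mathcal L$ with the topological invariance of the weights [Sae]. For all $n$ one has $\mathcal L=1/w-1$, where $w$ is the smallest weight [Br, Ab]. The problem is therefore whether the topology determines the smallest weight. To our knowledge this has remained open for $n>3$.

We show that it does not. More precisely, we prove (Theorem 4.3):

*For every $m\geq 1$ there are quasi–homogeneous isolated singularities $f_0,\dots,f_m$ of multiplicity $3$, in a common number of variables and of the same embedded topological type, such that*
$$\mathcal L(f_l)+1=3^l\,(\mathcal L(f_0)+1),\qquad 0\le l\le m.$$

The closest earlier work is the recent preprint [O1]. It gives topologically equivalent quasi–homogeneous germs of multiplicities $2$ and $3$, and thereby answers Zariski's multiplicity question and Arnold's corank problem [Ar] in the negative. We take our general plan from [O1]. In particular, the following devices appear there:

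- comparing spectra modulo $2$ through the triple angle formula, which leads to two product conditions;
- realizing weights by chains and their tails;
- adding pure powers so that strong approximation applies.

We prove these steps in the form needed here, so nothing below depends on the results of [O1].

The main theorem of [O1] makes no assertion about $\mathcal L$. Its product conditions are solved by a machine computation with a matrix of $896$ columns, which does not control the small weights. Furthermore, auxiliary variables whose weights may be as small as any in the relation are added to both germs.

There are three new ingredients. The first is a solution of the product conditions in closed form, with enough free parameters to separate the smallest weights. The second is a realization by chains whose auxiliary weights are all at least $1/27$. The third is a lemma on cyclotomic units, which replaces the two tensor squares of [O1]. Adding one fixed polynomial in eight variables then suffices.

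These tools also give an explicit dimension in Arnold's problem, which asks whether the corank of the Hessian is a topological invariant. The corank is invariant for $n\le3$, and its parity is always invariant, cf. [Sam]. The theorem of [O1] does not specify its dimension, and the four–variable examples of [O2] both have vanishing Hessian. We obtain a counterexample for every $n\ge10^4$ from a $2\times3$ matrix (Theorem 5.2). We do not determine the smallest possible dimension in either problem.

The first paragraph recalls the classical results that we use. The second contains the arithmetic, and the third turns relations among weights into singularities. The two applications occupy the last two paragraphs.

## 1. Quasi–homogeneous singularities and Seifert forms

Sums of polynomials are always taken in disjoint sets of variables.

### 1.1. Weights

**1.1.1. Definition.** A *quasi–homogeneous singularity* is a polynomial $f(z_1,\dots,z_n)$ with an isolated critical point at $0$ which has degree $1$ for rational weights $w_i\in(0,\frac12]$.

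Two singularities have the same *topological type* if a germ of a homeomorphism of $(\mathbf C^n,0)$ carries one zero set onto the other.

**1.1.2. Definition.** A *chain* is a quasi–homogeneous singularity of the form
$$z_1^{a_1}z_2+\dots+z_{r-1}^{a_{r-1}}z_r+z_r^{a_r},\qquad r\ge1,\ a_i\ge2 .$$
Its weights satisfy $w_{i+1}=1-a_iw_i$ and $w_r=1/a_r$. We call $w_1$ its *head*. Its *tail* is the chain in $z_2,\dots,z_r$ obtained by setting $z_1=0$, and is empty if $r=1$.

We only need the following elementary case of the formula of [Br, Ab].

**1.1.3. Lemma.** *Let $f$ be a quasi–homogeneous singularity in $n\ge2$ variables. Suppose that $z_1$ has the smallest weight $w$ and that $f|_{z_1=0}$ has an isolated critical point. Then $\mathcal L(f)=1/w-1$.*

**Proof.** Write a point of the punctured unit ball as $z=(r^{w_i}y_i)$ with $|y|=1$ and $0<r\le1$. Then $|z|\le r^w$ and $\partial_if(z)=r^{1-w_i}\partial_if(y)$. Hence
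$$|\nabla f(z)|\ge c\,r^{1-w}\ge c\,|z|^{1/w-1}.$$

On the other hand, the $n-1$ equations $\partial_2f=\dots=\partial_nf=0$ have a solution $y\ne0$, and $y_1\neq0$ by hypothesis. Along the curve $z=(r^{w_i}y_i)$ we have $|\nabla f|=c'r^{1-w}$ and $|z|\ge|y_1|r^w$. Thus no smaller exponent is possible. ∎

### 1.2. Seifert forms

**1.2.1. Notation.** We denote the Milnor lattice of $f$ by $L_f$, its Seifert form by $S$ and its monodromy by $T$. The form $S$ is unimodular and
$$S(y,x)=(-1)^nS(Tx,y).\tag{1.1}$$
In particular $T$ is an isometry, and any isomorphism of Seifert forms respects the monodromies. For quasi–homogeneous $f$, the order of $T$ divides the common denominator of the weights. The *spectrum* of $f$ is then the multiset of rational numbers $\alpha$ given by
$$\sum_\alpha t^\alpha=\prod_{i=1}^n\frac{t^{w_i}-t}{1-t^{w_i}}.\tag{1.2}$$

**1.2.2. Theorem.** *Let $f$ and $g$ be quasi–homogeneous singularities.*

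a) (Sakamoto [Sak]) *We have $L_{f+g}=L_f\otimes L_g$. The monodromy is the tensor product of the monodromies. The Seifert form is the tensor product of the Seifert forms, up to a sign depending only on the numbers of variables.*

b) (Steenbrink, Némethi [St, N], cf. [BH]) *If $f$ and $g$ have the same number of variables and the same spectrum modulo $2\mathbf Z$, then their Seifert forms are isomorphic over $\mathbf R$.*

c) (Hertling–Mase [HM, Theorem 1.3]) *If $f$ is a sum of chains and $T$ has characteristic polynomial $\prod_d\Phi_d^{c_d}$, then as a $\mathbf Z[T]$–module*
$$L_f\cong\bigoplus_{j\ge1}\mathbf Z[T]\Big/\Big(\prod_{c_d\ge j}\Phi_d(T)\Big).$$
*In particular, the eigenvalues of $T$ determine this module.*

d) (Durfee, Kato [Du, Ka]) *If $f$ and $g$ have the same number $n\ge4$ of variables and their Seifert forms are isomorphic over $\mathbf Z$, then they have the same topological type.*

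### 1.3. Characters of the spectrum

**1.3.1. Definition.** For $k\in\mathbf Z$ set $\sigma_f(k)=\sum_\alpha e^{\pi ik\alpha}$. By Fourier inversion on a finite cyclic group, these numbers determine the spectrum modulo $2\mathbf Z$. By (1.2), $\sigma_{f+g}=\sigma_f\sigma_g$.

We call $k$ *admissible* if it is even or prime to $6$. We call $w\in(0,1)$ *triadic* if its denominator is a power of $3$. Denominators always refer to lowest terms. For admissible $k$ and triadic $w$ put
$$\varphi_k(w)=\begin{cases}(1-w)/w& k\text{ even},\ kw/2\in\mathbf Z,\\ -1& k\text{ even},\ kw/2\notin\mathbf Z,\\ i\cot(\pi kw/2)&k\text{ prime to }6,\end{cases}$$
and put $\varphi_k(\frac12)=i^k$. All these numbers are finite and non–zero, and
$$\varphi_k(w)\varphi_k(1-w)=(-1)^k=\varphi_k(\tfrac12)^2.\tag{1.3}$$

**1.3.2. Lemma.** *If every weight of $f$ is triadic or equal to $\frac12$, then $\sigma_f(k)=\prod_i\varphi_k(w_i)$ for all admissible $k$.*

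**Proof.** Substitute $t^x=e^{(\pi ik+\epsilon)x}$ in (1.2). As $\epsilon\to0$, the $i$–th factor tends to $\varphi_k(w_i)$. ∎

**1.3.3. Remark.** For even $k$ the lemma says that the trace of a power of the monodromy is, up to sign, the dimension of the corresponding twisted sector. This sector is the Milnor ring of $f$ restricted to the fixed subspace. The formula goes back to [MO]. For general finite symmetry groups it is derived by the same passage to the limit in [K, §5].

## 2. Stabilization

We write $\zeta_N=e^{2\pi i/N}$ and $\mathcal O=\mathbf Z[\zeta_{35}]$. A symmetric form $B$ on a lattice $M$ extends to a hermitian form on $M\otimes\mathcal O$ by $B(x\otimes\lambda,y\otimes\mu)=B(x,y)\lambda\bar\mu$. In the same way it extends to $M\otimes\mathbf C$.

### 2.1. Lemma

*Every totally positive unit of $R_i=\mathbf Q(\zeta_{3^i})\cap\mathbf R$ is the square of a unit of $R_i$.*

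**Proof.** We may assume $i\ge1$. The Galois group $\Gamma$ of $R_i$ is cyclic of order $3^{i-1}$, and the units modulo squares form a group of order $2^{|\Gamma|}$. It therefore suffices to show that the $\Gamma$–equivariant sign map from the units to $\mathbf F_2[\Gamma]$ is onto. This is clear for $i=1$.

Let $i\ge2$ and let $\Gamma_0\subset\Gamma$ be the subgroup of order $3$. By induction, the units of $R_{i-1}$ give all $\Gamma_0$–invariant sign vectors. The quotient of $\mathbf F_2[\Gamma]$ by these is $\mathbf F_2[X]/(\Phi_{3^{i-1}})$. This is a simple module, since $2$ is a primitive root modulo every power of $3$.

It remains to find one unit whose sign vector is not $\Gamma_0$–invariant. For $\theta=2\pi/3^i$, the unit $2\cos\theta$ has the $\Gamma_0$–conjugates $2\cos\theta$ and $2\cos(\theta\pm2\pi/3)$. They sum to zero, so their signs are not all equal. ∎

### 2.2. Proposition

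*Let $M$ be a lattice with an automorphism $T$ whose order is a power of $3$. Let $B$ and $B'$ be $T$–invariant unimodular symmetric forms on $M$. Assume that*

i) *$B$ and $B'$ are $T$–equivariantly isometric over $\mathbf R$;*

ii) *$B$ is indefinite on every non–zero eigenspace of $T$ in $M\otimes\mathbf C$.*

*Then $(M\otimes\mathcal O,B')$ and $(M\otimes\mathcal O,B)$ are isometric by an $\mathcal O[T]$–linear map.*

**Proof.** Write $B'(x,y)=B(ax,y)$. Then $a$ is an automorphism of $M$ which commutes with $T$, and $a^*=a$, where $*$ denotes the adjoint for $B$. We look for an $\mathcal O[T]$–linear automorphism $g$ of $M\otimes\mathcal O$ with $g^*g=a$.

Let $V_i\subset M\otimes\mathbf Q(\zeta_{35})$ be the kernel of $\Phi_{3^i}(T)$. We only consider the indices $i$ with $V_i\neq0$. The $V_i$ form an orthogonal decomposition for both forms, and $V_i$ is a vector space over $E_i=\mathbf Q(\zeta_{35\cdot3^i})$. We write $\det_i$ for the determinant on $V_i$ over $E_i$.

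There are unique $E_i$–valued hermitian forms $H_i,H_i'$ on $V_i$ whose traces down to $\mathbf Q(\zeta_{35})$ are $B,B'$. At a complex embedding of $E_i$ they become the restrictions of $B,B'$ to an eigenspace of $T$ in $M\otimes\mathbf C$.

*The determinant.* Since $a$ is defined over $\mathbf Z$, the number $\det_ia$ is a unit of $\mathbf Z[\zeta_{3^i}]$. Its conjugates are the determinants of $a$ on complex eigenspaces. They are positive real numbers, because by i) we have $a=r^*r$ for some real $r$ commuting with $T$. By 2.1,
$$\textstyle\det_ia=x_i^2$$
with a unit $x_i$ of $R_i$. The residue field of $R_i$ at $3$ is $\mathbf F_3$, so we may choose the sign of $x_i$ such that $x_i\equiv1$ there.

We will solve
$$g^*g=a,\qquad\textstyle\det_ig=x_i\ \text{ for all }i,\tag{2.1}$$
first by an automorphism $g_p$ of $M\otimes\mathcal O\otimes\mathbf Z_p$ for each prime $p$, and then rationally.

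*The prime $3$.* As $l\to\infty$, the numbers $\det_i(a^{(1+3^l)/2})=x_i^{1+3^l}$ converge $3$–adically to $x_i$. By compactness, a subsequence of these powers of $a$ converges to an automorphism $b$ of $M\otimes\mathbf Z_3$. It is self–adjoint, commutes with $a$ and $T$, and has $\det_ib=x_i$.

Since $-1$ is not a power of $3$ modulo $35$, there is an idempotent $e\in\mathcal O\otimes\mathbf Z_3$ with $\bar e=1-e$. Then $g_3=e\,ab^{-1}+\bar e\,b$ solves (2.1).

*The primes $p\ne3$.* Here $M\otimes\mathcal O\otimes\mathbf Z_p$ is the orthogonal sum of its intersections with the $V_i\otimes\mathbf Q_p$. These are lattices over the maximal orders of the $E_i\otimes\mathbf Q_p$. They are unimodular for $H_i$ and $H_i'$, since $E_i/\mathbf Q(\zeta_{35})$ is unramified at $p$.

As $35\cdot3^i$ is not a prime power, $E_i$ is unramified over its real subfield at all finite primes. Hence each of these lattices has an orthonormal basis for either form. This is [J, §7] at inert primes, and is elementary at split primes. Mapping one basis to the other gives $g_p$ with $g_p^*g_p=a$. The unit $x_i/\det_ig_p$ then has norm $1$. Multiplying one basis vector by it, we obtain (2.1).

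*The rational solution.* The forms $H_i$ and $H_i'$ have the same signatures by i), and their discriminants differ by the norm $x_i\bar x_i$. By Landherr's theorem [Sch, Ch. 10] they are isometric. Rescaling one vector of an orthogonal basis by an element of norm $1$ gives a rational solution $g_0$ of (2.1).

*Approximation.* The element $g_pg_0^{-1}$ is a $p$–adic point of $\prod_i\mathrm{SU}(V_i,H_i)$. It carries the $p$–adic completion of $g_0(M\otimes\mathcal O)$ onto that of $M\otimes\mathcal O$. Hence the finite adelic points which carry the first lattice onto the second form a non–empty open set.

By ii), each $\mathrm{SU}(V_i,H_i)$ is a simply connected, absolutely almost simple group over $E_i\cap\mathbf R$ which is non–compact at infinity. By strong approximation [PR, Theorem 7.12] its rational points are dense in its finite adelic points. The open set therefore contains a rational point $\gamma$, and $g=\gamma g_0$ is the required isometry. ∎

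### 2.3. Theorem

*Set*
$$h=u_1^3+\dots+u_6^3+y_1^5+y_2^7 .$$
*Let $F$ and $G$ have the same even number of variables. Suppose that each is a sum of chains with triadic weights and of an even number of squares. If $\sigma_F(k)=\sigma_G(k)$ for all admissible $k$, then $F+h$ and $G+h$ have isomorphic Seifert forms over $\mathbf Z$.*

**Proof.** Let $F_1$ and $G_1$ be obtained from $F$ and $G$ by adding the six cubes. A non–admissible $k$ is an odd multiple of $3$, and for such $k$
$$\sigma_{u^3}(k)=e^{\pi ik/3}+e^{2\pi ik/3}=0 .$$
Thus $\sigma_{F_1}(k)=\sigma_{G_1}(k)$ for all $k$, and the spectra of $F_1$ and $G_1$ agree modulo $2$.

By 1.2.2 c) we may identify their Milnor lattices with one $\mathbf Z[T]$–module $M$, which then carries two Seifert forms $S$ and $S'$. The squares come in pairs, so the order of $T$ is a power of $3$. Let $U$ be the power of $T$ with $U^2=T$. By (1.1) the forms
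$$B(x,y)=S(Ux,y),\qquad B'(x,y)=S'(Ux,y)$$
are symmetric. They are also unimodular and $T$–invariant, and they satisfy 2.2 i) by 1.2.2 b).

To check 2.2 ii), extend all Seifert forms sesquilinearly. The Seifert matrix of $u^3$ is $\pm\begin{pmatrix}1&-1\\0&1\end{pmatrix}$. The vectors $e_\pm=(1,\zeta_6^{\pm1})$ are eigenvectors of the monodromy for the two primitive cube roots of unity. Up to a common sign, the form takes the values $\sqrt3\,\zeta_{12}^{\pm1}$ on them.

Every non–zero eigenspace of $T$ in $M\otimes\mathbf C$ contains a vector
$$y\otimes e_+^{\otimes s}\otimes e_-^{\otimes(6-s)},\qquad 0\le s\le6,$$
where $y$ is a non–isotropic eigenvector for $F$. Replace $s$ by one of $s\pm3$ which lies in the same range. The eigenvalue is unchanged, and the value of the form changes sign. So $B$ is indefinite on this eigenspace.

By 2.2 there is an $\mathcal O[T]$–linear isometry between the hermitian forms $B'$ and $B$ on $M\otimes\mathcal O$.

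Finally, the Milnor lattice of $y_1^5+y_2^7$ is $\mathbf Z[\zeta_5]\otimes\mathbf Z[\zeta_7]=\mathcal O$, and its monodromy is multiplication by a primitive $35$–th root of unity. Its Seifert form is invariant under the monodromy. It therefore has the form $(\lambda,\mu)\mapsto\ell(\lambda\bar\mu)$ with an additive map $\ell:\mathcal O\to\mathbf Z$. By 1.2.2 a), the Seifert forms of $F+h$ and $G+h$ are, up to a common sign,
$$\ell\big(B(U^{-1}x,y)\big)\quad\text{and}\quad\ell\big(B'(U^{-1}x,y)\big)$$
on $M\otimes\mathcal O$. The isometry above identifies them. ∎

## 3. Relations among weights

### 3.1. Definition

A *relation* is a finite formal sum $\rho=\sum e_w[w]$ of triadic numbers with integer coefficients such that $\sum e_w=0$ and $\prod\varphi_k(w)^{e_w}=1$ for all admissible $k$.

Relations form a group. For triadic $w$ we set
$$\Delta(w)=[w]+\Big[\frac{1-w}3\Big]+\Big[\frac{1+w}3\Big]-\Big[\frac w3\Big].$$

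The following criterion is a variant of the one in [O1].

### 3.2. Proposition

*Let $w_\nu$ be finitely many triadic numbers with the same denominator $d$, and let $e_\nu$ be integers with $\sum e_\nu=0$. For $c\in\mathbf Z$ put $\Pi(c)=\prod_\nu|w_\nu-c|^{e_\nu}$. If*
$$\Pi(0)=\Pi(1)\quad\text{and}\quad\Pi(2)\Pi(-2)=\Pi(-1)\Pi(3),\tag{3.1}$$
*then $\sum e_\nu\Delta(w_\nu)$ is a relation.*

**Proof.** The coefficients sum to $2\sum e_\nu=0$.

Let $k$ be prime to $6$ and put $\theta=\pi kw/6$. Since $\pi k/6\equiv\pm\pi/6$ modulo $\pi$, the identity
$$\cot3\theta\,\cot(\tfrac\pi6-\theta)\,\cot(\tfrac\pi6+\theta)=\cot\theta$$
shows that each $\Delta(w)$ contributes $i^2=-1$ to the product in 3.1. The whole product is $(-1)^{\sum e_\nu}=1$.

Now let $k$ be even. The terms $[w_\nu]$ have denominator $d$. Together they contribute $\Pi(1)/\Pi(0)=1$ if $d$ divides $k/2$, and $(-1)^{\sum e_\nu}=1$ otherwise.

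All other terms have denominator $3d$. If $3d$ does not divide $k/2$, they again contribute $(-1)^{\sum e_\nu}=1$. If it does, they contribute
$$\prod_\nu\Big(\frac{2+w_\nu}{1-w_\nu}\cdot\frac{2-w_\nu}{1+w_\nu}\cdot\frac{w_\nu}{3-w_\nu}\Big)^{e_\nu}=\frac{\Pi(-2)\Pi(2)\Pi(0)}{\Pi(1)\Pi(-1)\Pi(3)}=1. \qquad ∎$$

### 3.3. Lemma

*Let $w<\frac12$ be triadic with denominator $3^j$.*

a) *There is a chain with head $w$ and triadic weights in at most $2j$ variables.*

b) *If $w\le\frac{13}{27}$, there is a chain with head $w$ and triadic weights whose tail only has weights $\ge\frac1{27}$.*

*In both cases all monomials of the chain have ordinary degree at least $3$.*

**Proof.** We choose an exponent $a\ge2$, pass from $w$ to the next weight $w'=1-aw$, and repeat.

a) If $w>\frac13$, take $a=2$, so that $0<w'<\frac13$. If $w\le\frac13$, take $a=3\lfloor1/(3w)\rfloor$. Then $0\le w'<\frac12$, and the denominator is divided by at least $3$. We stop when $w'=0$, which happens after at most $2j$ steps.

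b) Stop if $w=\frac13$, with the last monomial a cube. Otherwise choose $a$ as follows.

| range of $w$ | exponent $a$ | range of $w'$ |
|---|---|---|
| $\frac{26}{81}<w\le\frac{13}{27}$ | $2$ | $[\frac1{27},\frac{29}{81})$ |
| $\frac{14}{81}\le w\le\frac{26}{81}$ | $3$ | $[\frac1{27},\frac{13}{27}]$ |
| $\frac{13}{81}<w<\frac{14}{81}$ | $5$ | $(\frac{11}{81},\frac{16}{81})$ |
| $0<w\le\frac{13}{81}$ | the largest multiple of $3$ with $w'\ge\frac1{27}$ | $[\frac1{27},\frac{29}{81})$ |

In the last line $a\ge6$, so $w'\le1-6w$. Maximality gives $w'<\frac1{27}+3w$. Together these yield $3w'<\frac{29}{27}$.

Thus all later weights lie in $[\frac1{27},\frac{13}{27}]$, and it remains to see that the process stops. A step with $a=2$ doubles the distance from $\frac13$. A step with $a=5$ multiplies the distance from $\frac16$ by five. Both distances are non–zero, so every run of either kind is finite. Furthermore, a step with $a=5$ is never followed by one with $a=2$. An infinite process would therefore contain infinitely many steps with $3\mid a$. This is impossible, since each such step lowers the denominator and no step raises it.

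In both cases the last exponent is a power of $3$, which gives the statement on degrees. ∎

### 3.4. Construction

Let $\rho$ be a relation. Replace each $[w]$ with $w>\frac12$ by $2[\frac12]-[1-w]$. The result has the form
$$2e[\tfrac12]+\rho_+-\rho_-,\tag{3.2}$$
where $\rho_\pm$ are sums of triadic numbers below $\frac12$ with non–negative coefficients. We assume $e\ge0$. For each term of $\rho_+$ and $\rho_-$, counted with multiplicity, choose a chain with that head as in 3.3.

Let $F$ be the sum of $2e$ squares, the chains for $\rho_+$, and the tails of the chains for $\rho_-$. Let $G$ be the sum of the chains for $\rho_-$ and the tails of the chains for $\rho_+$. If $F$ has an odd number of variables, add one cube to both.

We call $(F+h,\,G+h)$ a *realization* of $\rho$.

### 3.5. Corollary

*The two members of a realization have the same number of variables and isomorphic Seifert forms over $\mathbf Z$.*

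**Proof.** The weights of $F$ minus the weights of $G$ form the sum (3.2). The replacement in 3.4 preserves the sum of the coefficients, and by (1.3) it preserves the product of the $\varphi_k$. Hence $F$ and $G$ have the same number of variables, and $\sigma_F(k)=\sigma_G(k)$ for admissible $k$ by 1.3.2. Now apply 2.3. ∎

## 4. The Łojasiewicz exponent

Fix $m\ge1$. We solve (3.1) by an alternating sum over the vertices of a parallelepiped. In discrete tomography such sums are the standard way to produce configurations whose projections vanish in finitely many given directions, cf. [HT]. Here we must also arrange that all the resulting weights have the same denominator.

### 4.1. Construction

Let
$$C=\{0\}\cup\{\pm3^i,\ \pm2\cdot3^i:0\le i\le m\}.$$
For the elements $c\neq0$ of $C$ choose distinct powers of two $n_c\geq 1$. Put
$$N=3\sum_{c\ne0}|c|\,n_c,\qquad n_0=3^m\Big(1+N+\sum_{c\ne0}n_c\Big),\qquad P=\Big(\sum_{c\in C}n_c\Big)!\,.$$
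Let $I_0=\{c\in C:c<0\}$ and $I_1=I_0\cup\{0\}$. For a subset $I\subset C$ set
$$s_I=1+P\Big(N+\sum_{c\in I}n_c\Big),\qquad a_I=P\Big(\sum_{c\in I}c\,n_c-\sum_{c\in I_0}c\,n_c\Big),\qquad e_I=(-1)^{|I|-|I_0|}.$$
Directly from the definitions,
$$0\le a_I<s_I/3,\qquad a_I=0\iff I\in\{I_0,I_1\},\qquad s_{I_1}>3^ms_{I_0}.\tag{4.1}$$

The $s_I$ are prime to $P$, and in particular to $3$. They are also pairwise coprime. Indeed, the subset sums of the $n_c$ are distinct. A prime dividing both $s_I$ and $s_J$ for $I\ne J$ would divide a non–zero difference of two subset sums, and hence would divide $P$.

By the Chinese remainder theorem we can choose an integer $b>0$ with
$$b\equiv1\pmod 3,\qquad b\equiv-a_I\pmod{s_I}\ \text{ for all }I .$$
Let $d>1$ be a power of $3$ with $d\equiv1$ modulo $\prod_Is_I$, and put
$$w_I=\frac{a_I+b/d}{s_I},\qquad v=w_{I_1}.$$

There are arbitrarily large such $d$. As $d\to\infty$ we have $w_I\to a_I/s_I$, while $w_{I_0}/v=s_{I_1}/s_{I_0}$ is constant. By (4.1) we may therefore fix $d$ so large that
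$$0<w_I<\tfrac13\ \text{ for all }I,\qquad v<\tfrac1{27},\qquad w_I>3^mv\ \text{ for }I\ne I_1.\tag{4.2}$$

### 4.2. Lemma

*For $1\le l\le m$, the sum*
$$\rho_l=\sum_{I\subset C}e_I\Big([w_I]-\Big[\frac{w_I}{3^l}\Big]+\sum_{i=0}^{l-1}\Big(\Big[\frac{1-3^{-i}w_I}3\Big]+\Big[\frac{1+3^{-i}w_I}3\Big]\Big)\Big)$$
*is a relation.*

**Proof.** The integer $a_Id+b$ is divisible by $s_I$ and prime to $3$. Hence every $w_I$ is triadic with denominator $d$. Clearly $\sum e_I=0$.

Let $c\in C$. Adding $c$ to a subset $I$ which does not contain it increases $a_I$ by $Pc\,n_c$ and $s_I$ by $Pn_c$. It therefore leaves
$$s_I(w_I-c)=a_I-cs_I+b/d$$
unchanged, while it reverses the sign $e_I$. These factors cancel in pairs, so
$$\prod_I|w_I-c|^{e_I}=\prod_Is_I^{-e_I}$$
is independent of $c\in C$.

For $0\le i<m$, the value $\Pi(c)$ of the family $(3^{-i}w_I,e_I)$ is $\prod_I|w_I-3^ic|^{e_I}$. The number $3^ic$ lies in $C$ for each of the six values of $c$ in (3.1). Thus (3.1) holds, and $\sum_Ie_I\Delta(3^{-i}w_I)$ is a relation. The sum of these relations for $0\le i<l$ is $\rho_l$. ∎

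### 4.3. Theorem

*For every $m\ge1$ there are quasi–homogeneous singularities $f_0,\dots,f_m$ of multiplicity $3$, in a common number of variables and of the same topological type, such that*
$$\mathcal L(f_l)+1=3^l\,(\mathcal L(f_0)+1),\qquad0\le l\le m.$$
*They can be chosen to be sums of chains.*

**Proof.** We have $e_{I_1}=-1$. By (4.2), the term $[v/3^l]$ occurs in $\rho_l$ with coefficient $1$, the term $[v]$ occurs with coefficient $-1$, and all other terms lie in $(v,\frac49)$.

Let $(F_l,G_l)$ be a realization of $\rho_l$ built from the chains of 3.3 b). It contains no squares. The weights of the tails, of $h$ and of the possible extra cube are all at least $\frac1{27}>v$. Hence the smallest weight of $F_l$ is $v/3^l$, that of $G_l$ is $v$, and both are heads of chains. Put
$$f_0=G_1+\dots+G_m,\qquad f_l=F_l+\sum_{l'\ne l}G_{l'}\quad(1\le l\le m).$$

By 3.5 and 1.2.2 a), all the $f_l$ have the same number of variables and isomorphic Seifert forms. By 1.2.2 d) they have the same topological type. They contain cubes and no monomials of lower degree, so their multiplicity is $3$.

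For $0\le l\le m$, the smallest weight of $f_l$ is $v/3^l$, and it is the head of a chain. Setting that variable equal to zero leaves a sum of chains. By 1.1.3 we obtain $\mathcal L(f_l)+1=3^l/v$. ∎

## 5. An explicit example

The weights of the last paragraph have very large denominators. If one does not need to control the smallest weight, there is a much more economical solution of (3.1).

### 5.1. Construction

We work in the group ring $\mathbf Z[\mathbf Q^\times]$, with basis elements $\langle q\rangle$ and product $\langle q\rangle\langle q'\rangle=\langle qq'\rangle$. For $a\in\{1,2,4\}$ put
$$A_a=\langle a-9\rangle-\langle a\rangle,\qquad D_a=\langle a-18\rangle+\langle a+18\rangle-\langle a+9\rangle-\langle a-27\rangle .$$
Explicitly:

| $a$ | $A_a$ | $D_a$ |
|---|---|---|
| $1$ | $\langle-8\rangle-\langle1\rangle$ | $\langle-17\rangle+\langle19\rangle-\langle10\rangle-\langle-26\rangle$ |
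| $2$ | $\langle-7\rangle-\langle2\rangle$ | $\langle-16\rangle+\langle20\rangle-\langle11\rangle-\langle-25\rangle$ |
| $4$ | $\langle-5\rangle-\langle4\rangle$ | $\langle-14\rangle+\langle22\rangle-\langle13\rangle-\langle-23\rangle$ |

The minors
$$X_1=A_2D_4-A_4D_2,\qquad X_2=A_4D_1-A_1D_4,\qquad X_4=A_1D_2-A_2D_1$$
satisfy
$$\sum_aX_aA_a=0,\qquad\sum_aX_aD_a=0.\tag{5.1}$$

Write $X_a=\sum_qe_{a,q}\langle q\rangle$. For each $a$ we have $\sum_qe_{a,q}=0$ and $\sum_q|e_{a,q}|\le16$. By the table, every $q$ which occurs is an integer dividing
$$Q=2^7\cdot5^3\cdot7^2\cdot11\cdot13\cdot17\cdot19\cdot23=832\,880\,048\,000 .$$
Since $3^{25}=847\,288\,609\,443$, the number $\tau=Q/3^{25}$ lies between $0.98$ and $1$. Whenever $e_{a,q}\ne0$ we set
$$w_{a,q}=\frac a9+\frac\tau q=\frac{3^{23}a+Q/q}{3^{25}} .$$
This number has denominator $3^{25}$.

### 5.2. Theorem

*For every $n\ge10^4$ there are two quasi–homogeneous singularities in $n$ variables which have the same topological type and whose Hessians have ranks $4$ and $0$. Their multiplicities are $2$ and $3$.*

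**Proof.** We first locate the $w_{a,q}$. In $X_1$ we have $|q|\ge26$, and in $X_2$ we have $|q|\ge13$. So the corresponding weights lie in $(0,\frac12)$.

In $X_4$ the element $\langle11\rangle$ has coefficient $1$, and $\frac12<w_{4,11}<1$. Every other $q$ in $X_4$ satisfies $q\ge20$ or $q\le-16$, so that $0<w_{4,q}<\frac49+\frac1{20}<\frac12$. Thus all $w_{a,q}$ are triadic, and exactly one of them exceeds $\frac12$.

Next we verify (3.1). For $c\in\mathbf Z$,
$$w_{a,q}-c=\frac{a-9c}9\Big(1+\frac{9\tau}{q(a-9c)}\Big).$$
For non–zero integers $q$ put $\psi(\langle q\rangle)=|1+9\tau/q|$. This is positive, since $9\tau\notin\mathbf Z$. Extend $\psi$ to integral combinations of these elements so that it turns sums into products. Since $\sum_qe_{a,q}=0$, the factors $(a-9c)/9$ cancel, and
$$\Pi(c)=\psi\Big(\sum_aX_a\langle a-9c\rangle\Big).$$
Applying $\psi$ to the two equations (5.1) gives exactly the two equations (3.1). By 3.2, $\rho=\sum e_{a,q}\Delta(w_{a,q})$ is a relation.

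The only terms of $\rho$ above $\frac12$ are $[w_{4,11}]$ and $[(1+w_{4,11})/3]$, each with coefficient $1$. So $e=2$ in (3.2). Take a realization built from the chains of 3.3 a). Its first member contains four squares and its second member contains none. All other monomials have degree at least $3$.

There are at most $4\cdot48=192$ chains. Their heads have denominator at most $3^{26}$, so each chain has at most $52$ variables. Counting also the squares, the possible extra cube and $h$, each member has at most
$$192\cdot52+4+1+8=9997$$
variables. Add the same number of cubes to both members until there are $n$ variables. By 3.5 and 1.2.2 a), d), the resulting singularities have the same topological type. ∎
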